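\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SK}{SK}
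\DeclareMathOperator{\SL}{SL}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Infinite reduced Whitehead groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a biquaternion division algebra over the function field of a complex fourfold whose reduced Whitehead group is infinite, and a connected reductive group over $\C(x_1,x_2,x_3)$ with infinitely many $R$-equivalence classes. In neither statement can the transcendence degree be lowered. The construction also works over $\Qbar$, over $p$-adic fields, and over algebraically closed fields of odd characteristic other than $\overline{\F}_p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected linear algebraic group over a field $F$. Two points of $G(F)$ are \defi{$R$-equivalent} if they are the values at $0$ and $1$ of a rational map $\A^1_F \dashrightarrow G$. The equivalence classes form a group $G(F)/R$. When $G = \SL_1(D)$ for a central division algebra $D$, a theorem of Voskresenski\u{\i} \cite[\S18]{Vos} identifies this group with the \defi{reduced Whitehead group}
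\[
	\SK_1(D) := \{ d \in D^\times : \Nrd(d) = 1\}/[D^\times,D^\times].
\]
This is also the group that measures the failure of the Kneser--Tits conjecture for the isotropic group $\SL_2(D)$.

It is a long-standing problem to decide whether $G(F)/R$ is finite when $F$ is finitely generated over an algebraically closed field, a local field or the prime field (see the surveys \cite{CT11,Gil09}). Finiteness is known for local fields of characteristic $0$ \cite{Vos} and for number fields \cite{Gil97}. Over the function field of a complex variety it is known for tori \cite{CS77,CGP04}, and for all groups when the variety has dimension at most $2$ (see \cite{CGP04}, and \cite{dJHS} for type $E_8$). In the other direction, Platonov \cite{Pla76a,Pla76b} showed that $\SK_1(D)$ can be nonzero, and even infinite. His computations reduce to $R$-equivalence on tori, so they produce infinite groups only over fields that are far from finitely generated.

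The purpose of this paper is to show that finiteness fails for function fields over algebraically closed fields and over $p$-adic fields. Over $\C$ it fails in dimension $3$, the first case left open. We do not treat fields that are finitely generated over the prime field.

To see what is involved, consider the algebra $(a,b)\otimes(c,t)$ over $\C((a))((b))((c))((t))$. Its four standard generators commute up to sign, so every product of commutators has leading term $\pm1$. The scalar $\sqrt{-1}$ has reduced norm $1$ and therefore gives a nonzero class in $\SK_1$. The algebra constructed below has this shape at infinitely many valuations. We find elements $g_1, g_2,\dots$ of reduced norm $1$ such that $g_j$ has leading term $\pm\sqrt{-1}$ at the $j$th of these valuations and $\pm 1$ at the others.

\subsection{Construction of the algebra}\label{subsec:construction}
Let $k$ be a field of characteristic different from $2$ containing $\sqrt{-1}$, and let $s \in k^\times$. Let $K = k(X)$ be the function field of the threefold
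\[
	X : (1-z_1^2)(1-z_2^2)(1-z_3^2)(1-z_4^2) = s
\]
in $\A^4_k$, and write $u_i = 1-z_i^2$. For an indeterminate $t$, define
\[
	D := (u_1,u_2)\otimes_{K(t)}(u_3,t).
\]
Let $Q$ be the quaternion algebra $(u_1,u_2)$ over $K$, and let $L = K(\sqrt{u_3})$. Then $Q_L := Q\otimes_K L$ is a subring of $D$, and on it we have $\Nrd_D = \Norm_{L/K}\circ\Nrd_{Q_L}$. Set
\[
	G := \ker\left(\Norm_{L/K}\circ\Nrd_{Q_L} : \Res_{L/K}\GL_1(Q_L) \to \G_m\right).
\]
This is a connected reductive $K$-group, being a form of $\{(g,g') \in \GL_2\times\GL_2 : \det(gg') = 1\}$. The inclusion $Q_L \subset D$ gives a homomorphism $G_{K(t)} \to \SL_1(D)$.

\subsection{Statement of the results}
We consider the following choices of $k$ and $s$.
\begin{enumerate}
	\item[(a)] $k$ is algebraically closed of characteristic $0$, and $s = 3$.
	\item[(b)] $k$ is algebraically closed of characteristic $p > 2$, and $s$ is transcendental over $\F_p$.
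	\item[(c)] $s \in \Q_p$ is transcendental over $\Q$, and $k$ is a sufficiently large finite extension of $\Q_p$.
\end{enumerate}

\begin{theorem}\label{thm:SK1}
	In each of the cases {\rm(a)}, {\rm(b)} and {\rm(c)}, $D$ is a division algebra and the map $G(K) \to \SK_1(D)$ has infinite image. In particular, $\SK_1(D)$ is infinite.
\end{theorem}

By a theorem of Rost \cite[\S17]{KMRT}, the reduced Whitehead group of a biquaternion algebra over $F$ embeds in $\HH^4(F,\Z/2)$. It is therefore trivial if $F$ has transcendence degree at most $3$ over an algebraically closed field. The center of $D$ has transcendence degree $4$.

\begin{theorem}\label{thm:R}
	In each of the cases {\rm(a)}, {\rm(b)} and {\rm(c)}, the group $G(K)/R$ is infinite.
\end{theorem}

\begin{cor}\label{cor:rational}
	Let $k_0$ be a local field of characteristic $0$, or an algebraically closed field of characteristic different from $2$ that is not algebraic over a finite field. Then there are a connected reductive group over $k_0(x_1,x_2,x_3)$, and a semisimple simply connected group over $k_0(x_1,x_2,x_3,x_4)$, each with infinitely many $R$-equivalence classes.
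\end{cor}

\subsection{Outline of the proofs}
The general fiber of $z_3 : X \to \A^1$ is birational to a K3 surface. In \S\ref{sec:fibers} we show that $Q$ splits on certain fibers attached to elliptic curves with complex multiplication. If $z_3 = \zeta$ and $z_3 = \zeta'$ are two such fibers and $f = (z_3-\zeta)/(z_3-\zeta')$, then the symbol $\xi = (u_1,u_2,f)$ is unramified. The involution exchanging $z_2$ and $z_3$ has a rational quotient, on which the corestriction of $\xi$ must vanish. Thus $\xi$ is equal to its conjugate, which visibly dies over $L$. This makes $f$ a reduced norm from $Q_L$ and gives a point of $G(K)$; see \S\ref{sec:symbols}.

In \S\ref{sec:leading} we compute the leading term of this point at a valuation where $s$ is small. The result depends only on whether $\zeta$ and $\zeta'$ are close to $1$ or to $-1$. In \S\ref{sec:parameters} we choose infinitely many fibers for which these signs can be prescribed independently.

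Several of these ideas have precedents in the study of algebraic cycles. Cycles in fibers with complex multiplication were used by Schoen \cite{Sch86}. Nori \cite{Nor89} distinguished infinitely many cycles by means of their fields of definition. Symbols that are unramified for reasons like those in \S\ref{sec:symbols} go back to Colliot-Th\'el\`ene and Ojanguren \cite{CO89}, and Gabber \cite[Appendice]{CT02} detected unramified classes by total degeneration.

\subsection{Notation}
All fields have characteristic different from $2$. For a field $F$ we write $\HH^n(F) = \HH^n(F,\Z/2)$, and $(a_1,\dots,a_n)$ for the cup product of the classes of $a_1,\dots,a_n \in F^\times$. We identify $\HH^2(F)$ with $(\Br F)[2]$. We write $a \sim b$ if $a/b$ is a square. Over an extension of $k$ we have $-1 \sim 1$, and hence $(a,a) = 0$.

If $v$ is a discrete valuation with residue field $\kappa(v)$, then $\partial_v : \HH^n(F) \to \HH^{n-1}(\kappa(v))$ is the residue map. A class over a function field $F/k$ is \defi{unramified} if its residue vanishes at every discrete valuation that is trivial on $k$. We use the following standard facts (see \cite[Part I, \S\S7--10]{GMS}).
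\begin{itemize}
	\item Residues commute with corestriction. So the corestriction of an unramified class along a finite separable extension is unramified.
	\item A class in $\HH^n(F(x))$ with no residue on $\A^1_F$ comes from $\HH^n(F)$.
	\item An unramified class over $k(x_1,\dots,x_m)$ comes from $k$.
	\item The maps from $\HH^n(F)$ to $\HH^n(F(x))$ and to $\HH^n(F((x)))$ are injective.
\end{itemize}
We also use the theorem of Merkurjev and Suslin \cite[Theorem 12.2]{MS82} that $(a,b,c) = 0$ if and only if $c$ is a reduced norm from the quaternion algebra $(a,b)$. In \S\S\ref{sec:leading}--\ref{sec:proofs} valuations may have any rank.

\section{Fibers on which the quaternion algebra splits}\label{sec:fibers}

For $\tau \in k\setminus\{0,1\}$, let $Z_\tau \subset \A^3_k$ be the surface
\[
	Z_\tau : (1-z_1^2)(1-z_2^2)(1-z_3^2) = \tau.
\]
It is smooth and integral. The functions $u_i = 1-z_i^2$ are units on it, so $\calA := (u_1,u_2)$ is an element of $\Br Z_\tau$.

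We say that $\lambda \in k \setminus\{0,1,-1\}$ is \defi{admissible} if $\lambda$ and $\lambda-1$ are squares in $k$ and there exists $\varphi \in k(y)$ such that
\begin{equation}\label{eq:admissible}
	\varphi \sim y, \qquad \varphi - 1 \sim y-\lambda, \qquad \varphi-\lambda \sim y-1 \qquad \text{in } k(y).
\end{equation}
Set $\tau(\lambda) = -4\lambda/(\lambda-1)^2$. This is different from $0$ and $1$ because $\lambda \ne 0,-1$.

\begin{prop}\label{prop:split}
	If $\lambda$ is admissible and $\tau = \tau(\lambda)$, then $\calA = 0$ in $\Br Z_\tau$.
\end{prop}

The proof has two steps. The first is a change of variables showing that $Z_\tau$ dominates the Kummer surface of the square of a Legendre curve; compare \cite{AOP,vGT}. The second is an instance of the fact that the Brauer class attached by $2$-descent to a rational point of an elliptic curve is trivial \cite[Proposition 2.2]{Wit04}. We verify it by comparing residues on the $x$-line, as is done in \cite[\S2]{CV15}.

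\begin{proof}
	Since $Z_\tau$ is smooth, it suffices to show that $\calA$ vanishes over $k(Z_\tau)$. Consider the equations
	\[
		z_3 = \frac{y+x}{y-x}, \qquad u_1 = \frac{\lambda(y-x)(x-1)}{(\lambda-1)\,x\,(y-\lambda)}.
	\]
	The first expresses $z_3$ as a fractional linear function of $x/y$. For fixed $x/y$, the second expresses $u_1$ as a fractional linear function of $y$. As $z_3$ and $u_1$ are algebraically independent, these equations define $x,y \in k(Z_\tau)$ with $k(x,y) = k(z_3,u_1)$. We find $u_3 = -4xy/(y-x)^2$, and then
	\begin{gather*}
		u_2 = \frac{\tau}{u_1u_3} = \frac{(y-x)(y-\lambda)}{(\lambda-1)\,y\,(x-1)},\\
		1-u_1 = \frac{(x-\lambda)(\lambda x-y)}{(\lambda-1)\,x\,(y-\lambda)}, \qquad
		1-u_2 = \frac{(y-1)(\lambda x-y)}{(\lambda-1)\,y\,(x-1)}.
	\end{gather*}
	Put $P(x) = x(x-1)(x-\lambda)$. The last two formulas show that $P(x)P(y) \sim (1-u_1)(1-u_2) = (z_1z_2)^2$. Hence the class
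	\[
		\calB := \bigl(P(x)P(y),\ x(x-1)(y-1)(x-\varphi)\bigr) \in \HH^2(k(x,y))
	\]
	vanishes over $k(Z_\tau)$. We will show that $(u_1,u_2) = \calB$ in $\HH^2(k(x,y))$.

	Let $F = k(y)$. The two classes can have residues on $\A^1_F$ only at $x = 0,1,\lambda,y,\varphi$. Using that $-1$, $\lambda$ and $\lambda-1$ are squares, we find the following residues in $F^\times/F^{\times2}$.
	\[
	\renewcommand{\arraystretch}{1.2}
	\begin{array}{c|c|c}
		x & (u_1,u_2) & \calB \\ \hline
		0 & y-\lambda & P(y)(y-1)\,\varphi \\
		1 & y & P(y)(y-1)(\varphi-1) \\
		\lambda & 1 & (y-1)(\varphi-\lambda) \\
		y & 1 & 1 \\
		\varphi & 1 & P(\varphi)P(y)
	\end{array}
	\]
	By \eqref{eq:admissible} the two columns agree, so $(u_1,u_2) - \calB$ comes from $\HH^2(F)$. Over $F((x-\lambda))$ the function $u_1$ is a square, since it takes the value $1$ at $x = \lambda$. The second entry of $\calB$ is also a square there, by \eqref{eq:admissible}. Both classes thus vanish over $F((x-\lambda))$, and so their difference is zero.
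\end{proof}

Admissible values come from endomorphisms of the elliptic curve $E_\lambda : \eta^2 = y(y-1)(y-\lambda)$. For $e \in \{0,1,\lambda\}$, let $T_e = (e,0) \in E_\lambda[2]$.

\begin{lemma}\label{lem:CM}
	Let $k_1$ be a perfect field and let $\lambda \in k_1\setminus\{0,1,-1\}$. Suppose that $E_\lambda$ has an endomorphism $\psi$ over $k_1$ that fixes $T_0$ and exchanges $T_1$ and $T_\lambda$. Then there is a $c \in k_1^\times$ such that $\lambda$ is admissible over every field containing $k_1(\sqrt{-1},\sqrt{\lambda},\sqrt{\lambda-1},\sqrt{c})$.
\end{lemma}

\begin{proof}
	Define $\varphi \in k_1(y)$ by $\varphi\circ y = y\circ\psi$. The ramification index of $\psi$ at any point is its inseparable degree, which is odd. Let $T$ be a geometric point with $\psi(T) = T_e$. Comparing ramification indices at $T$, we see that $\varphi - e$ vanishes to odd order at $y(T)$ if and only if $T \in E_\lambda[2]$. In the same way, the only pole of $\varphi$ of odd order is $\infty$. So $\varphi - e \sim c(y-e')$, where $\psi(T_{e'}) = T_e$ and $c$ is the leading coefficient of $\varphi$. This gives \eqref{eq:admissible} once $c$ is a square.
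\end{proof}

\begin{remark}\label{rem:transposition}
	Suppose that an elliptic curve has an endomorphism acting as a transposition on the three points of order $2$. Write the curve as $\eta^2 = y(y^2+ay+b)$, with the fixed point at $(0,0)$. Over an algebraic closure it is isomorphic to $E_\lambda$, where $\lambda$ is the ratio of the roots of $y^2+ay+b$. The endomorphism then acts as in Lemma \ref{lem:CM}, and $\tau(\lambda) = -4b/(a^2-4b)$. We have $\lambda \neq -1$ if and only if $a \ne 0$.
\end{remark}

\section{Unramified symbols and corestriction}\label{sec:symbols}

We return to the threefold $X$ of \S\ref{subsec:construction}. We say that $\zeta \in k$ is \defi{special} if $1+\zeta$ and $1-\zeta$ are squares in $k$ and
\[
	1-\zeta^2 = s/\tau(\lambda)
\]
for some admissible $\lambda$. In this section we fix distinct special elements $\zeta$ and $\zeta'$, and set
\[
	f(z) = \frac{z-\zeta}{z-\zeta'}, \qquad \xi = \bigl(u_1,u_2,f(z_3)\bigr) \in \HH^3(K).
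\]

\begin{lemma}\label{lem:norm}
	We have $(u_3,f(z_3)) = 0$ in $\HH^2(k(z_3))$.
\end{lemma}

\begin{proof}
	The only possible residues on $\A^1_k$ are $1-\zeta^2$, $1-\zeta'^2$, $f(1)$ and $f(-1)$. These are squares, so the class is constant. It vanishes over the completion at $\infty$, where $f$ is a square.
\end{proof}

\begin{lemma}\label{lem:unramified}
	The class $\xi$ is unramified.
\end{lemma}

\begin{proof}
	Let $v$ be a discrete valuation of $K$ that is trivial on $k$, and let $K_v$ be the completion. If $v(u_i) < 0$, then $v(z_i) < 0$, and so $u_i = -z_i^2(1-z_i^{-2})$ is a square in $K_v$. We claim that $\xi$ then vanishes over $K_v$. This is clear if $i = 1$ or $i = 2$. If $i = 3$, then $f(z_3)$ is a unit with residue $1$, hence a square. Suppose that $i = 4$. The element $s = \tau(\lambda)(1-\zeta^2)$ is a square in $k$, so $u_2 \sim u_1u_3$ in $K_v$. Thus $\xi = (u_1,u_3,f(z_3))$ over $K_v$, and this is zero by Lemma \ref{lem:norm}.

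	We may therefore assume that $v(u_i) \ge 0$ for all $i$. As $u_1u_2u_3u_4 = s$, all of the $u_i$ are units and all of the $z_i$ are integral. Denoting reductions by bars, we have
	\[
		\partial_v(\xi) = v(f(z_3))\cdot(\bar u_1,\bar u_2).
	\]
	If $v(f(z_3)) \neq 0$, then $\bar z_3$ is $\zeta$ or $\zeta'$. In that case $(\bar z_1,\bar z_2,\bar z_4)$ is a $\kappa(v)$-point of $Z_{\tau(\lambda)}$ for an admissible $\lambda$, and $(\bar u_1,\bar u_2)$ is the value of $\calA$ at this point. It is zero by Proposition \ref{prop:split}.
\end{proof}

\begin{prop}\label{prop:symmetry}
	We have $\bigl(u_1,u_2,f(z_3)\bigr) = \bigl(u_1,u_3,f(z_2)\bigr)$ in $\HH^3(K)$.
\end{prop}

\begin{proof}
	Let $\sigma$ be the involution of $K$ exchanging $z_2$ and $z_3$. We must show that $\xi + \sigma\xi = 0$. Set $A = (1-z_2)(1-z_3)$ and $B = (1+z_2)(1+z_3)$. Then
	\[
		B = \frac{s}{u_1u_4A}, \qquad z_2+z_3 = \frac{B-A}{2}, \qquad z_2z_3 = \frac{A+B}{2}-1.
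	\]
	So $K$ has degree at most $2$ over $K_0 := k(z_1,z_4,A)$. It follows that $K_0$ is the fixed field of $\sigma$ and that it is purely transcendental over $k$.

	By Lemma \ref{lem:unramified} the class $\Cor_{K/K_0}(\xi)$ is unramified, so it comes from some $\gamma \in \HH^3(k)$. Restricting to $K$ gives $\xi+\sigma\xi = \gamma_K$. Solving $z_4^2 = 1-s/(u_1u_2u_3)$ by Hensel's lemma, we can embed $K$ in $k(z_2,z_3)((1/z_1))$. In this field $u_1$ is a square, so $\xi$ and $\sigma\xi$ both vanish over it. Since $\HH^3(k)$ injects into its cohomology, $\gamma = 0$.
\end{proof}

Let $\iota$ denote the nontrivial automorphism of $L/K$.

\begin{cor}\label{cor:element}
	There exist $h \in L^\times$ and $g \in G(K)$ such that
	\[
		h\,\iota(h) = f(z_3) \qquad\text{and}\qquad \Nrd_{Q_L}(g) = \iota(h)/h.
	\]
\end{cor}

\begin{proof}
	Lemma \ref{lem:norm} provides $h$. Since $u_3$ is a square in $L$, Proposition \ref{prop:symmetry} shows that $\xi$ vanishes over $L$. So $f(z_3) = \Nrd_{Q_L}(q)$ for some $q \in Q_L^\times$. The element $g = q/h$ has reduced norm $f(z_3)/h^2 = \iota(h)/h$, whose norm to $K$ is $1$.
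\end{proof}

\section{Computation of leading terms}\label{sec:leading}

The next proposition rests on the standard description of commutators in a tame totally ramified division algebra (see \cite[Chapter 11]{TW15}). We give the argument in full.

\begin{prop}\label{prop:leading}
	Let $v$ be a valuation of $k$ with $v(s) > 0$, whose residue field $\kappa$ has characteristic different from $2$. Then $D$ is a division algebra, and there are a subgroup $U \subset D^\times$ and a homomorphism $\rho_v : U \to \kappa^\times$ with the following properties.
	\begin{enumerate}
		\item\label{it:commutators} The group $[D^\times,D^\times]$ is contained in the kernel of $\rho_v$.
		\item\label{it:values} Let $\zeta \ne \zeta'$ be special elements with $v(\zeta'+1) > 0$, and let $g$ be as in Corollary \ref{cor:element}. Then $g \in U$, and
		\[
			\rho_v(g) = \begin{cases} -1 & \text{if } v(\zeta-1) > 0,\\ \phantom{-}1 & \text{if } v(\zeta+1) > 0.\end{cases}
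		\]
	\end{enumerate}
\end{prop}

\begin{proof}
	Let $\Gamma = v(k^\times)\oplus\Z e_1\oplus\Z e_2\oplus\Z e_3\oplus\Z e_4$, ordered lexicographically. The $e_j$ are then positive, and every integral combination of them is smaller than every positive element of $v(k^\times)$. Extend $v$ to a valuation $w$ of $k(z_1,z_2,z_3,t)$ by setting
	\[
		w\Bigl(\sum_m c_m(1-z_1)^{m_1}(1-z_2)^{m_2}(1-z_3)^{m_3}t^{m_4}\Bigr) = \min_m\Bigl(v(c_m) + \sum_j m_je_j\Bigr).
	\]
	This has value group $\Gamma$ and residue field $\kappa$. We have $w(u_j) = e_j$ for $j \le 3$, and $w(t) = e_4$. Since $s/(u_1u_2u_3)$ has positive value, the equation $z_4^2 = 1-s/(u_1u_2u_3)$ has a solution in the henselization. So $w$ extends to $K(t)$ with the same value group and residue field.

	Let $i_1,i_2,i_3,i_4$ be the standard generators of $D$. Their squares are $u_1,u_2,u_3,t$, and any two of them commute or anticommute. By a \defi{monomial} we mean an element $a\,i_1^{n_1}i_2^{n_2}i_3^{n_3}i_4^{n_4}$ with $a \in K(t)^\times$ and $n_j \in \{0,1\}$. We give it the value $w(a) + \frac12\sum n_je_j \in \frac12\Gamma$. A product of monomials is a monomial, values add under multiplication, and monomials commute up to sign.

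	The sixteen elements $\frac12\sum n_je_j$ are distinct modulo $\Gamma$. So the expansion of a nonzero $d \in D$ in the standard basis has a unique term of least value. We call it the \defi{leading term} of $d$ and denote its value by $w(d)$. If $d$ and $d'$ have leading terms $m$ and $m'$, then $dd' - mm'$ is a sum of monomials of value greater than $w(mm')$. Hence $dd' \ne 0$ and $w(dd') = w(d)+w(d')$. This shows that $D$ is a division algebra and that $w$ is a valuation on it.

	Let $U = \{d \in D^\times : w(d) = 0\}$. The leading term of $d \in U$ lies in $K(t)$; let $\bar d \in \kappa^\times$ be its residue. The map $d \mapsto \bar d$ is a homomorphism, and we define
	\[
		\rho_v(d) = \bar d^{\,2}.
	\]
	For $d,d' \in D^\times$ we have $w(dd' - \epsilon d'd) > w(d'd)$ for some $\epsilon = \pm1$. So $dd'd^{-1}d'^{-1}$ lies in $U$ and has residue $\epsilon$. This proves \eqref{it:commutators}.

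	For \eqref{it:values}, write $h = a+bi_3$ with $a,b \in K$, so that $\iota(h) = a-bi_3$. Then $\iota(h)/h$ lies in $U$. Its residue is $1$ if $w(h) \in \Gamma$, and $-1$ otherwise. Let $g \mapsto g^*$ be quaternion conjugation on $Q_L$. It is the identity on $L$ and multiplies each monomial by $\pm 1$, so it preserves $w$. From $gg^* = \iota(h)/h$ we deduce that $g \in U$. The elements $g$ and $g^*$ then have the same leading term, and so $\rho_v(g)$ is the residue of $\iota(h)/h$.

	It remains to compute $2w(h) = w(f(z_3))$. If $v(\zeta+1) > 0$, then $z_3-\zeta$ is a unit with residue $2$. The same applies to $z_3 - \zeta'$, so in this case $w(h) = 0$. If $v(\zeta-1) > 0$, then $w(z_3-\zeta) = w(z_3-1) = e_3$, and so $w(h) = e_3/2 \notin \Gamma$.
\end{proof}

\section{Choice of the fibers}\label{sec:parameters}

\begin{prop}\label{prop:parameters}
	In each of the cases {\rm(a)}, {\rm(b)} and {\rm(c)} there are distinct special elements $\zeta_0,\zeta_1,\ldots \in k$ with the following property. For every sequence of signs $\epsilon_j = \pm1$ there is a valuation $v$ of $k$, of residue characteristic different from $2$, such that $v(s) > 0$ and $v(\zeta_j-\epsilon_j) > 0$ for all $j$.
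\end{prop}

The signs will be prescribed by means of the following lemma.

\begin{lemma}\label{lem:signs}
	Let $k'$ be a subfield of $k$ containing $s$, and let $v'$ be a valuation of $k'$ with $v'(s) > 0$ and residue characteristic different from $2$. Let $\zeta_j,\tau_j \in k$ satisfy $\zeta_j^2 = 1-s/\tau_j$ for $j \ge 0$. Assume that, for all $j$,
	\begin{enumerate}
		\item\label{it:unit} $\tau_j$ is a unit for every extension of $v'$ to $k$, and
		\item\label{it:new} $\zeta_j \notin k'(\zeta_0,\dots,\zeta_{j-1},\tau_j)$.
	\end{enumerate}
	Then for any signs $\epsilon_j$ there is an extension $v$ of $v'$ to $k$ with $v(\zeta_j-\epsilon_j) > 0$ for all $j$.
\end{lemma}

\begin{proof}
	Suppose that $v$ has been defined on $k'(\zeta_0,\dots,\zeta_{j-1})$, and extend it in any way to $k'(\zeta_0,\dots,\zeta_j)$. By \eqref{it:unit}, $\zeta_j$ has residue $\pm1$. By \eqref{it:new}, there is an automorphism of the larger field over the smaller one that sends $\zeta_j$ to $-\zeta_j$. After composing with it if necessary, the residue is $\epsilon_j$. This defines $v$ on the union of these fields, and we then extend it to $k$.
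\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:parameters} in cases {\rm(b)} and {\rm(c)}]
	Let $\Pi$ be the prime field. It suffices to find special elements $\zeta_j$ for which the $\tau_j = s/(1-\zeta_j^2)$ are distinct and algebraic over $\Pi$. Indeed, the polynomials $1-s/\tau_j$ are then independent modulo squares in $\overline\Pi(s)$. So Lemma \ref{lem:signs} applies to the $s$-adic valuation of $k' = \Pi(s)$.

	In case (b), let $q$ be a power of $p$ and choose $b \in \F_q$ such that $1-b$ is a nonsquare. The $q$-Frobenius endomorphism of
	\begin{equation}\label{eq:curve}
		\eta^2 = y(y^2+2y+b)
	\end{equation}
	fixes $(0,0)$ and exchanges the other two points of order $2$. By Lemma \ref{lem:CM} and Remark \ref{rem:transposition}, $b/(b-1) = \tau(\lambda)$ for an admissible $\lambda \in k$. As $q$ and $b$ vary this gives infinitely many values $\tau_j \in \overline{\F}_p$. Since $k$ is algebraically closed, the elements $\zeta_j = \sqrt{1-s/\tau_j}$ are special.

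	In case (c), let $n > 1$ run over the squarefree integers with $n \equiv 1 \bmod 4$ and $p \mid 2n$. Take an elliptic curve over $\Qbar \subset \Qbar_p$ whose endomorphism ring is the maximal order $\Z[\sqrt{-n}]$. The endomorphism $\psi = \sqrt{-n}$ satisfies $\psi^2 \equiv 1$ and $\psi \not\equiv 1$ modulo $2$, so it acts as a transposition on the points of order $2$. Let $\lambda$ be as in Remark \ref{rem:transposition}. We have $\lambda \ne -1$ since $n \ne 1$. The values $\tau(\lambda)$ are distinct for distinct $n$, because $\tau(\lambda)$ determines the $j$-invariant.

	The prime $p$ ramifies in $\Q(\sqrt{-n})$, so the prime above it has order at most $2$ in the class group. Hence the completions of the Hilbert class field above $p$ have degree at most $4$ over $\Q_p$. The Hilbert class field contains the $j$-invariant, so $k_1 = \Q_p(\lambda,\sqrt{-n})$ has degree at most $24$ over $\Q_p$. Moreover, $\psi$ is defined over $k_1$ as an endomorphism of $E_\lambda$ (see \cite[Chapter II]{Sil94} for both facts). Adjoin to $k_1$ the four square roots in Lemma \ref{lem:CM}, then $\zeta = \sqrt{1-s/\tau(\lambda)}$, and then $\sqrt{1+\zeta}$ and $\sqrt{1-\zeta}$. The resulting field has degree bounded independently of $n$, and $\zeta$ is special over every field containing it. As $\Q_p$ has only finitely many extensions of bounded degree, a single finite extension contains all of these fields.
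\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:parameters} in case {\rm(a)}]
	We apply Lemma \ref{lem:signs} to the $3$-adic valuation of $\Q$. Each $\tau_j$ will be of the form $\tau(\lambda)$ for a curve $E_\lambda$ with complex multiplication. The $j$-invariant $256(\lambda^2-\lambda+1)^3/(\lambda^2(\lambda-1)^2)$ is then an algebraic integer. So $\lambda$ and $\lambda-1$ are units at all odd places, and condition \eqref{it:unit} holds.

	Suppose that $\zeta_0,\dots,\zeta_{j-1} \in \Qbar \subset k$ have been chosen. Let $\ell$ be a large prime that splits completely in $M = \Q(\sqrt{-1},\zeta_0,\dots,\zeta_{j-1})$. By the Weil bound there is a $b \in \F_\ell^\times$ such that $b$ is a square while $1-b$ and $3-2b$ are nonsquares. Let $E/\F_\ell$ be the curve \eqref{eq:curve}. It is isogenous to $\eta^2 = y(y^2-4y+4-4b)$, whose $2$-torsion is rational because $b$ is a square. So $4$ divides $\#E(\F_\ell)$. As $\ell \equiv 1 \bmod 4$, we have $\#E(\F_\ell) \ne \ell+1$, and thus $E$ is ordinary.

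	Let $\widetilde E/\Z_\ell$ be the canonical lift of $E$ \cite[Appendix]{Mes72}. The Frobenius endomorphism of $E$ lifts to $\widetilde E$. Since $1-b$ is a nonsquare, the lift acts as a transposition on the points of order $2$. The fixed point is the lift of $(0,0)$, which is defined over $\Z_\ell$. So $\widetilde E$ has complex multiplication and an equation $\eta^2 = y(y^2+\tilde ay+\tilde b)$ over $\Z_\ell$ lifting \eqref{eq:curve}. Fix an embedding $\Qbar \subset \Qbar_\ell$. Lemma \ref{lem:CM} and Remark \ref{rem:transposition} give an admissible $\lambda \in \Qbar$ such that $\tau_j := \tau(\lambda)$ lies in $\Z_\ell^\times$ and reduces to $b/(b-1)$.

	Now $1-3/\tau_j$ reduces to the nonsquare $(3-2b)/b$. So the special element $\zeta_j := \sqrt{1-3/\tau_j}$ does not lie in $\Q_\ell$. Since $M(\tau_j) \subset \Q_\ell$, condition \eqref{it:new} holds.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

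\begin{proof}[Proof of Theorem \ref{thm:SK1}]
	Let $\zeta_0,\zeta_1,\dots$ be as in Proposition \ref{prop:parameters}. For $j \ge 1$, let $g_j \in G(K)$ be given by Corollary \ref{cor:element} with $(\zeta,\zeta') = (\zeta_j,\zeta_0)$. For $i \ge 1$, let $v_i$ be a valuation of $k$ corresponding to the signs $\epsilon_i = 1$ and $\epsilon_j = -1$ for all $j \ne i$. By Proposition \ref{prop:leading}, $D$ is a division algebra and
	\[
		\rho_{v_i}(g_j) = \begin{cases} -1 & \text{if } i = j,\\ \phantom{-}1 & \text{if } i \ne j.\end{cases}
	\]
	Each $\rho_{v_i}$ is trivial on $[D^\times,D^\times]$. The $g_j$ therefore have distinct images in $\SK_1(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:R}]
	Points of $G(K)$ that are $R$-equivalent have $R$-equivalent images in $\SL_1(D)(K(t))$. By Voskresenski\u{\i}'s theorem, the map $G(K) \to \SK_1(D)$ thus factors through $G(K)/R$. Its image is infinite by Theorem \ref{thm:SK1}.
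\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rational}]
	There are a finite separable extension $k/k_0$ and an $s \in k$ as in (a), (b) or (c). The field $K$ is finite and separable over $F = k_0(z_1,z_2,z_3)$. A rational map $\A^1_F \dashrightarrow \Res_{K/F}G$ defined at $0$ and $1$ gives a rational map $\A^1_K \dashrightarrow G$ with the same values there. So $(\Res_{K/F}G)(F)/R$ surjects onto $G(K)/R$, which is infinite. The same argument applies to $\Res_{K(t)/F(t)}\SL_1(D)$.
\end{proof}

\begin{remark}
	In case (a) each $g_j$ is defined over the function field of $X$ over some number field. These number fields grow with $j$, and the proof depends on this growth. The construction therefore says nothing about finiteness over a fixed finitely generated extension of $\Q$.
\end{remark}

\end{document}
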